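\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{rem}[teo]{Remark}
\newtheorem{question}[teo]{Question}
\newtheorem{conjecture}[teo]{Conjecture}

\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}

\title{Absolute continuity of the harmonic measure near locally symmetric metrics of higher rank.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,g_0)$ be a closed irreducible locally symmetric manifold of non-compact type and of rank at least four. We prove that for every Riemannian metric which is $C^0$-close to $g_0$, the exit law of the Brownian motion on the Furstenberg boundary is equivalent to the Lebesgue measure, with a square integrable density. Hence the rigidity conjectured by Sullivan in negative curvature has no counterpart in rank four or more, and the Poisson boundary does not change under small deformations of the metric. The result follows from a theorem on periodic perturbations of the heat kernel. On the partial flag manifolds, the same conclusion holds as soon as the rank is at least two.
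\end{abstract}

\section{Introduction.}

The Brownian motion on the universal cover of a closed manifold leaves a trace at infinity, its harmonic measure. We study what the class of this measure remembers of the metric. In negative curvature, it is expected to detect local symmetry. The following conjecture goes back to D. Sullivan \cite{Su}:

\begin{conjecture}[Sullivan]\label{sullivan}
If the harmonic measures of a closed negatively curved manifold are equivalent to the visual measures, then the manifold is locally symmetric.
\end{conjecture}

For surfaces this is a theorem of A. Katok \cite{Ka} (see also F. Ledrappier \cite{Le}). Several other results indicate that a harmonic measure is rarely absolutely continuous:
\begin{itemize}
\item In a Euclidean domain, a uniformly small perturbation of the Laplacian can have a singular harmonic measure \cite{CFK}.
\item V. Kaimanovich and V. Le Prince \cite{KL} conjectured that finitely supported random walks have singular harmonic measures. This was recently proved for Fuchsian groups by T. B\'enard \cite{Be} and by P. Kosenko and G. Tiozzo \cite{KT}, and for many real hyperbolic lattices by N. Bogachev \cite{Bog}.
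\item In simple groups of higher rank, singularity is known for Zariski dense discrete subgroups of infinite covolume \cite{KZ,LTV}.
\end{itemize}
The discretization of \cite{LS} does produce absolutely continuous harmonic measures for lattices, but it is designed to reproduce exactly those of the symmetric metric.

Let now $(M,g_0)=\Gamma\backslash X$ be a closed locally symmetric manifold of non-compact type and of rank $r\geq2$. We always assume that $M$ is \emph{irreducible}, i.e. that no finite cover of $M$ is a Riemannian product. A curvature hypothesis would make the problem empty, since every non-positively curved metric on $M$ is locally symmetric \cite{BGS}. But no such hypothesis is needed to state it. For any metric on $M$, the Poisson boundary of the lifted Brownian motion is carried by the Furstenberg boundary $\F$ of $X$ \cite{LS,K1,K2}, and $\F$ is a smooth manifold. Conjecture \ref{sullivan} thus takes the following form:

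\begin{question}\label{question}
Let $g$ be a metric on $M$ whose harmonic measures on $\F$ are equivalent to the Lebesgue measure. Is $g$ locally symmetric?
\end{question}

We show that the answer is negative for every $M$ of rank at least four, and that the counterexamples fill an open set of metrics.

\begin{maintheorem}\label{thmBM}
Assume that $r\geq4$. There is $\tau>0$ such that, for every smooth metric $g$ on $M$ with $e^{-\tau}g_0\leq g\leq e^{\tau}g_0$, the following holds. Almost every Brownian path of $(X,g)$ converges to a point of $\F$, and the law $\nu_x$ of this point, for paths starting at $x$, is equivalent to the Lebesgue measure, with a density in $L^2$.
\end{maintheorem}

\begin{cor}\label{corPoisson}
For these metrics, $\varphi\mapsto\left(x\mapsto\int\varphi\,d\nu_x\right)$ is a $\Gamma$-equivariant isometry from $L^\infty(\F,\mathrm{Leb})$ onto the space of bounded harmonic functions of $(X,g)$. In particular, the Poisson boundary, as a $\Gamma$-space with a measure class, does not depend on $g$.
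\end{cor}

\begin{rem}
Irreducibility is necessary. On a product of four hyperbolic surfaces, moving one factor in its Teichm\"uller space makes the harmonic measure singular, because the boundary map between two non-conjugate cocompact Fuchsian representations is singular. We do not decide question \ref{question} in ranks two and three, nor conjecture \ref{sullivan} itself.
\end{rem}

Theorem \ref{thmBM} is deduced from a statement about Markov chains.

\paragraph{Perturbations of the heat kernel.}
Let $d$ be the distance of $g_0$, and let $Q_0(x,dy)$ be the kernel of $e^{\Delta_{g_0}}$ on $X$. Let $m_x$ be the probability measure on $\F$ which is invariant under the stabilizer of $x$. We say that a sequence $x_n\in X$ converges to $\xi\in\F$ if $m_{x_n}\to\delta_\xi$. We fix a large constant $R$, depending only on $X$. For a $\Gamma$-invariant Borel Markov kernel $Q$ on $X$, we set
\[\eps=\eps(Q)=\sup_{x\in X}\int e^{R\,d(x,y)}\,|Q-Q_0|(x,dy).\]
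If $\eps$ is small, the Markov chain starting at $x$ converges almost surely to a point of $\F$ (lemma \ref{convergence}). We still denote the law of this point by $\nu_x$.

\begin{maintheorem}\label{thmChain}
Assume that $r\geq4$. There are $\eps_0>0$ and $C$ such that, if $\eps(Q)\leq\eps_0$, then for all $x\in X$ the measure $\nu_x$ is absolutely continuous and
\[\left\|\frac{d\nu_x}{dm_x}-1\right\|_{L^2(m_x)}\leq C\,\eps(Q).\]
\end{maintheorem}

\paragraph{The role of the rank.}
Here is the heuristic picture. A path conditioned to end at $\xi$ drifts along a flat, and diffuses in the $r-1$ directions of the flat transverse to its drift. The density of $\nu_x$ at $\xi$ then resembles the partition function of a directed polymer, the disorder being the restriction of the perturbation to the flat. For an independent and weak disorder, J. Imbrie and T. Spencer \cite{IS} and E. Bolthausen \cite{Bol} proved that polymers with at least three transverse directions are diffusive. The proof in \cite{Bol} rests on an $L^2$ bound for the partition function, and we follow this second moment strategy. The same threshold between ranks three and four appears in the work of M. Burger, O. Landesberg, M. Lee and H. Oh on directional flows \cite{BLLO}.

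Our disorder is periodic, so there is no independence to use. We replace it by a spectral gap on the quotients of $\F$. Spectral gaps were used by J. Bourgain \cite{Bou}, and by Y. Benoist and J.-F. Quint \cite{BQ2}, to obtain stationary densities for dense subgroups. The transfer operators which we use to follow the drift are those of \'E. Le Page \cite{LP}.

\paragraph{Partial flag manifolds.}
The spectral gap just mentioned holds in every rank $r\geq2$. It gives:

\begin{maintheorem}\label{thmPartial}
Assume that $r\geq2$, and let $\F'$ be a flag manifold of $X$ other than $\F$. If $g$ is $C^0$-close enough to $g_0$, then the image of $\nu_x$ in $\F'$ is equivalent to the Lebesgue measure, with a density in $L^2$.
\end{maintheorem}

\paragraph{Organisation of the paper.}
Sections \ref{secSym} and \ref{secAverage} contain estimates on the Poisson kernel of $X$. The spectral gap is proved in section \ref{secTransfer}, which is the only place where irreducibility is used. Section \ref{secBM} relates the Brownian motion to the kernels $Q$. Theorems \ref{thmChain}, \ref{thmBM} and \ref{thmPartial} are proved, in this order, in the last three sections.

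The letters $C$ and $c$ denote positive constants which depend only on $(M,g_0)$ and may change from line to line. We always assume $\eps\leq1$.

\section{Symmetric spaces and their boundaries.}\label{secSym}

For the classical facts recalled here, see \cite{He} and \cite{BQ1}.

Let $G$ be the identity component of the isometry group of $X$. Replacing $M$ by a finite cover, we assume that $\Gamma\subset G$. Let $K$ be the stabilizer of a point $o$, let $G=KAN$ be an Iwasawa decomposition with $A=\exp\fa$, and define $H(g)\in\fa$ by $g\in Ke^{H(g)}N$. We give $\fa$ the Euclidean structure for which $v\mapsto e^vo$ is isometric. Let $\rho$ be the half sum of the positive roots, counted with multiplicities. Let $K_0$ be the centralizer of $A$ in $K$, and let $P=K_0AN$. Then $\F=G/P$.

Let $U$ be the unipotent group whose Lie algebra is the sum of the negative root spaces. For $u\in U$, let $|u|$ be the norm of $\log u$. Let $\eta_0\in\F$ be the point whose stabilizer is $K_0AU$. The map $u\mapsto uP$ identifies $U$ with an open subset of $\F$ of full measure. The Haar measure of $U$ can be normalized so that
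\[m_o=p(u)\,du,\qquad p(u)=e^{-2\rho(H(u))}.\]
The symbols $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $L^1(U)$ and $L^2(U)$.

\paragraph{Horospherical coordinates.}
Each $x\in X$ is written in a unique way as $x=u_0e^vo$, with $u_0\in U$ and $v\in\fa$. We put $\sigma(x)=v$. The volume of $X$ is a constant multiple of $e^{2\rho(v)}du_0\,dv$. For $u\in U$ and $\lambda\in\fa^*$, we set
\[\beta(x,u)=v-H(e^{-v}u_0^{-1}ue^{v}),\qquad p^\lambda_x(u)=e^{(2\rho+i\lambda)(\beta(x,u))},\qquad p_x=p_x^0.\]
Then $m_x=p_x\,du$. The maps $\sigma$ and $\beta(\cdot,u)$ are vector valued Busemann functions, and they are $1$-Lipschitz. From this and from the unimodularity of $U$, we get
\begin{equation}\label{harnack}
p_y\leq e^{2|\rho|d(x,y)}p_x,\qquad\int_U p_{u_0e^vo}(u)\,du_0=1.
\end{equation}

For $\eta=g\eta_0$, let $\sigma_\eta(x,y)=\sigma(g^{-1}y)-\sigma(g^{-1}x)$. This does not depend on the choice of $g$. The functions $e^{i\lambda(\sigma(\cdot))}$ and $x\mapsto p_x^\lambda(u)$ are eigenfunctions of $\Delta_{g_0}$ with the same eigenvalue $2i\langle\lambda,\rho\rangle-\langle\lambda,\lambda\rangle$. Denoting by $\Lambda_0(\lambda)$ the exponential of this eigenvalue, we have, for real or complex $\lambda$,
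\begin{equation}\label{eigen}
\int e^{i\lambda(\sigma_\eta(x,y))}Q_0(x,dy)=\Lambda_0(\lambda),\qquad\int p_y^\lambda\,Q_0(x,dy)=\Lambda_0(\lambda)\,p_x^\lambda.
\end{equation}

Let $d_o$ be a $K$-invariant Riemannian distance on $\F$, and let $d_{go}=g_*d_o$. We have
\begin{equation}\label{lip}
d_y(\eta,\eta')+|\sigma_\eta(x,y)-\sigma_{\eta'}(x,y)|\leq Ce^{Cd(x,y)}d_x(\eta,\eta').
\end{equation}

\begin{lem}\label{poisson}
For $\lambda\in\fa^*$ with $|\lambda|\leq1$, we have:
\begin{enumerate}
\item $p\leq1$, and $\int_{|u|>T}p\,du\leq CT^{-c}$ for all $T>0$.
\item $\int|p_o^\lambda(uh)-p_o^\lambda(u)|\,du\leq C|h|^c$ for all $h\in U$.
\item The function $\vartheta=e^{-i\lambda(H(\cdot))}$ on $U\subset\F$ satisfies $\|\vartheta\circ k-\vartheta\|_{L^2(m_o)}\leq C\,\mathrm{dist}(k,1)^c$ for all $k\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $r$ proximal irreducible representations of $G$ whose highest weights $\omega_j$ are positive multiples of the fundamental weights. Endow them with $K$-invariant scalar products for which $A$ is symmetric, and let $e_j$ be unit highest weight vectors. Then $\omega_j(H(u))=\log\|ue_j\|$ and $\langle ue_j,e_j\rangle=1$. So $\omega_j(H(u))\geq0$, which gives $p\leq1$.

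The function $q_j=e^{-2\omega_j(H(\cdot))}$ extends to the real analytic function $kP\mapsto\langle ke_j,e_j\rangle^2$ on $\F$, and $U$ is the set where no $q_j$ vanishes. Since $q_j$ is analytic and non-zero, $m_o\{q_j\leq t\}\leq Ct^c$. The polynomial $\sum_j\|ue_j\|^2=\sum_jq_j^{-1}$ is proper on $U$, so it is at least $c|u|^c$ by the \L ojasiewicz inequality. This proves item 1.

For item 2 we may assume that $|h|\leq1$. The formula for $\omega_j(H)$ gives $|H(uh)-H(u)|\leq C(1+|u|)^C|h|$. Hence, for a small $c'>0$, on the set $\Omega=\{|u|\leq|h|^{-c'}\}$ we have $|p_o^\lambda(uh)-p_o^\lambda(u)|\leq C|h|^{1/2}p(u)$. By item 1, $p$ has mass at most $C|h|^c$ outside $\Omega$. The same is then true of $p(\cdot\,h)$, since both functions have total mass $1$.

For item 3, let $t=\mathrm{dist}(k,1)$ be small. On the set where all the $q_j$ are at least $t^{1/2}$, composition with $k$ changes each $\log q_j$, and hence $\vartheta$, by at most $Ct^{1/2}$. The complement of this set has measure at most $Ct^c$, and $|\vartheta|=1$.
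\end{proof}

\section{Averages along the root groups.}\label{secAverage}

Let $\alpha$ be a simple root, let $U_\alpha=\exp(\fg_{-\alpha}\oplus\fg_{-2\alpha})$, and let $P_\alpha$ be the parabolic subgroup generated by $P$ and $U_\alpha$. Let $\pi_\alpha$ be the projection of $\F$ onto $\F_\alpha=G/P_\alpha$. We have $U=U^\alpha\rtimes U_\alpha$, where $U^\alpha$ corresponds to the other negative roots, and the fibres of $\pi_\alpha$ in $U$ are the cosets $uU_\alpha$. For $V\in L^1(U)$, the image of $V\,du$ in $\F_\alpha$ is denoted by $\pi_\alpha V$. Its total variation is
\[\|\pi_\alpha V\|=\int_{U^\alpha}\left|\int_{U_\alpha}V(uh)\,dh\right|du.\]

Let $\delta_t$ be the automorphism of $U_\alpha$ which multiplies $\fg_{-\alpha}$ by $e^{-t}$ and $\fg_{-2\alpha}$ by $e^{-2t}$. Fix a smooth compactly supported probability density $a$ on $U_\alpha$ with $a(h^{-1})=a(h)$.

\begin{df}
The average along $U_\alpha$ at scale $e^{-t}$ is the operator
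\[A_{\alpha,t}V(u)=\int_{U_\alpha}V(u\,\delta_t(h))\,a(h)\,dh.\]
\end{df}

It is a contraction of $L^1(U)$ and a self-adjoint contraction of $L^2(U)$.

\begin{lem}\label{average}
There is $c>0$ such that, with $\chi(s)=\min(1,e^{-cs})$, the following holds for all $x\in X$, all $t\in\mathbb{R}$ and all $\lambda\in\fa^*$ with $|\lambda|\leq1$.
\begin{enumerate}
\item $\|(1-A_{\alpha,t})p_x^\lambda\|_1\leq C\chi\big(t-\alpha(\sigma(x))\big)$.
\item $\|A_{\alpha,t}p_x\|_2\leq Ce^{\rho(\sigma(x))}\chi\big(\alpha(\sigma(x))-t\big)$.
\item If $|V|\leq p_x$, then $\|A_{\alpha,t}V\|_1\leq\|\pi_\alpha V\|+C\chi\big(\alpha(\sigma(x))-t\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $x=u_0e^vo$, the change of variable $u=u_0e^vu'e^{-v}$ permutes the cosets of $U_\alpha$, multiplies the Haar measure by $e^{-2\rho(v)}$, and turns $A_{\alpha,t}$ into $A_{\alpha,t-\alpha(v)}$. So we may assume that $x=o$. Item 1 then follows from lemma \ref{poisson}.2. The other two items are obvious for $t\geq0$, so let $t<0$. Let $a_t$ be the density of the image of $a\,dh$ under $\delta_t$. It is bounded by $Ce^{t}$.

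For item 2, split $p$ according to whether $|u|\leq T$ or $|u|>T$, where $T\geq1$. The average of the first part is bounded by $Ce^{t}T^C$ and has mass at most $1$. The second part has $L^2$ norm at most $CT^{-c}$. Taking for $T$ a small power of $e^{-t}$ gives the result.

For item 3, let $u\in U^\alpha$ and $k\in U_\alpha$. We write
\[A_{\alpha,t}V(uk)=a_t(k)\int V(uh)\,dh+\int V(uh)\big(a_t(h^{-1}k)-a_t(k)\big)\,dh.\]
The first term has $L^1$ norm $\|\pi_\alpha V\|$. Next, $\int|a_t(h^{-1}k)-a_t(k)|\,dk\leq C\min(1,e^{t}|h|)$. Also $|h|\leq C|uh|$, because $uh\mapsto h$ is a group morphism. So the second term has $L^1$ norm at most $C\int_U\min(1,e^t|u|)\,p(u)\,du$, which is at most $Ce^{ct}$ by lemma \ref{poisson}.1.
\end{proof}

\section{Transfer operators.}\label{secTransfer}

We need two known results. The first one is Le Page's contraction property \cite{LP}, \cite[Chapter 13]{BQ1}, applied to the heat kernel.

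\begin{teo}[Le Page]\label{lepage}
For every small enough $\kappa>0$, there are $C,c>0$ such that, for all $n,x,\eta,\eta'$,
\[\int d_y(\eta,\eta')^{2\kappa}\,Q_0^n(x,dy)\leq Ce^{-cn}\,d_x(\eta,\eta')^{2\kappa}.\]
\end{teo}

We fix such a $\kappa\leq1$, smaller than the exponent in lemma \ref{poisson}.3. The second result is the strong spectral gap for irreducible lattices in semisimple groups without compact factors. When $G$ is simple of higher rank, it is a consequence of property (T). For the general case, see \cite{KS} and the references given in its introduction.

\begin{teo}\label{stronggap}
Some tensor power of the representation of $G$ on the space $L^2_0(\Gamma\backslash G)$ of functions with zero mean is weakly contained in the regular representation of $G$.
\end{teo}

\paragraph{The spaces $\B_\alpha$.}
Let $\alpha$ be a simple root, or the symbol $*$, in which case $\F_*$ is a point. The image of $m_x$ in $\F_\alpha$ is again denoted by $m_x$. For a complex measure $\mu\ll m_x$ on $\F_\alpha$, let $|\mu|_x=\|d\mu/dm_x\|_{L^2(m_x)}$. This norm dominates the total variation. By \eqref{harnack}, it satisfies $|\mu|_x\leq e^{|\rho|d(x,y)}|\mu|_y$.

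\begin{df}
$\B_\alpha$ is the Banach space of $\Gamma$-equivariant Borel families $\Psi=(\Psi_{x,\eta})_{x\in X,\eta\in\F}$ of complex measures on $\F_\alpha$ for which $\|\Psi\|=\|\Psi\|_0+[\Psi]$ is finite, where
\[\|\Psi\|_0=\sup_{x,\eta}|\Psi_{x,\eta}|_x,\qquad[\Psi]=\sup_{x,\,\eta\neq\eta'}\frac{|\Psi_{x,\eta}-\Psi_{x,\eta'}|_x}{d_x(\eta,\eta')^\kappa}.\]
The subspace of families of measures with total mass zero is denoted by $\B_\alpha^0$.
\end{df}

Thus $\B_*$ is an algebra of $\Gamma$-invariant functions on $X\times\F$, and each $\B_\alpha$ is a module over it. For complex $\lambda$ with $|\lambda|<1$, we define
\[(T_\lambda\Psi)_{x,\eta}=\int e^{i\lambda(\sigma_\eta(x,y))}\,\Psi_{y,\eta}\,Q(x,dy).\]
We write $S_\lambda$ for this operator when $Q=Q_0$, and we set $S=S_0$. These operators commute with the total mass map $\B_\alpha\to\B_*$, so they preserve $\B_\alpha^0$. By \eqref{lip}, if $R$ has been chosen large enough, they are bounded, they depend holomorphically on $\lambda$, and
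\begin{equation}\label{close}
\|T_\lambda-S_\lambda\|\leq C\eps,\qquad\|S_\lambda-S\|\leq C|\lambda|.
\end{equation}

\begin{pro}\label{gap}
There is $\theta\in\,]0,1/3[$ such that, for $\eps$ small enough:
\begin{enumerate}
\item For every simple root $\alpha$ and for $|\lambda|\leq2\theta$, the norm of $T_\lambda^n$ on $\B_\alpha^0$ is at most $Ce^{-cn}$.
\item There are $F_\lambda\in\B_*$ and $\Lambda(\lambda)\in\mathbb{C}$, holomorphic on the complex ball $|\lambda|<2\theta$, such that
\[T_\lambda F_\lambda=\Lambda(\lambda)F_\lambda,\quad F_0=1,\quad\Lambda(0)=1,\quad\|F_\lambda-1\|+|\Lambda(\lambda)-\Lambda_0(\lambda)|\leq C\eps.\]
\item If $r\geq4$, then $\displaystyle\int_{\lambda\in\fa^*,\,|\lambda|\leq\theta}|1-\Lambda(\lambda)|^{-2}\,d\lambda\leq C$.
\end{enumerate}
\end{pro}

\begin{proof}
We first study $S$. Since $\int m_y\,Q_0^n(x,dy)=m_x$, the Cauchy--Schwarz inequality gives, for every family $(\mu_y)$,
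\begin{equation}\label{jensen}
\left|\int\mu_y\,Q_0^n(x,dy)\right|_x^2\leq\int|\mu_y|_y^2\,Q_0^n(x,dy).
\end{equation}
Together with theorem \ref{lepage}, this yields
\begin{equation}\label{LY}
\|S^n\Psi\|_0\leq\|\Psi\|_0,\qquad[S^n\Psi]\leq Ce^{-cn}[\Psi].
\end{equation}

Let $\alpha$ be a simple root, and let $\Phi\in\B_\alpha^0$ be independent of $\eta$. The function $\varphi(g)=\frac{d\Phi_{go}}{dm_{go}}(gP_\alpha)$ belongs to $L^2_0(\Gamma\backslash G)$, and its squared norm is proportional to $\int_M|\Phi_x|_x^2\,dx$. The function associated to $S\Phi$ is
\[g\mapsto\int_{P_\alpha}\varphi(gs)\,d\mu_\alpha(s),\]
where $\mu_\alpha$ is the lift to $P_\alpha$ of the probability measure $\frac{dm_y}{dm_o}(P_\alpha)\,Q_0(o,dy)$ on $X=P_\alpha/(K\cap P_\alpha)$. This measure has a positive density.

The group $P_\alpha$ is not amenable. So, by theorem \ref{stronggap}, it has no almost invariant vectors in $L_0^2(\Gamma\backslash G)$. It follows that $\mu_\alpha$ acts on this space with norm less than $1$ \cite[Appendix G.4]{BHV}. The heat kernel of $M$ is bounded, so \eqref{jensen} gives
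\begin{equation}\label{decay}
\|S^{n+1}\Phi\|_0^2\leq C\int_M|(S^n\Phi)_x|_x^2\,dx\leq Ce^{-cn}\|\Phi\|_0^2.
\end{equation}
For a general $\Psi\in\B_\alpha^0$, set $\Phi_x=\int(S^n\Psi)_{x,\eta}\,dm_x(\eta)$. By \eqref{LY}, we have $\|S^n\Psi-\Phi\|_0\leq Ce^{-cn}\|\Psi\|$. Then \eqref{LY} and \eqref{decay} give $\|S^{2n+1}\Psi\|\leq Ce^{-cn}\|\Psi\|$. In particular, some power of $S$ has norm at most $1/4$ on $\B^0_\alpha$. By \eqref{close}, the same power of $T_\lambda$ has norm at most $1/2$ when $\eps$ and $\lambda$ are small. This proves item 1.

For $\alpha=*$, we run the same argument with the spectral gap of the Laplacian of $M$. It shows that $S$ has spectral radius less than $1$ on $\B_*$ modulo the constants. So $1$ is a simple isolated eigenvalue of $S$. For small $\eps$ and $\lambda$, let $\Lambda(\lambda)$ be the eigenvalue of $T_\lambda$ near $1$, and let $F_\lambda$ be the image of the constant function $1$ under the corresponding spectral projection. We have $T_01=1$, and $S_\lambda1=\Lambda_0(\lambda)1$ by \eqref{eigen}. So item 2 follows from \eqref{close}.

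For real $\lambda$ we have $\Lambda(-\lambda)=\overline{\Lambda(\lambda)}$. Therefore
\[1-\Lambda(\lambda)=-i\lambda(\ell)+q(\lambda)+O(|\lambda|^3),\]
where $\ell\in\fa$ and $q$ is a real quadratic form. By the Cauchy estimates, the remainder is uniform in $Q$, and $\ell$ and $q$ are within $C\eps$ of their values for $\Lambda_0$. Hence $|\ell|\geq|\rho|$ and $q(\lambda)\geq|\lambda|^2/2$. After decreasing $\theta$, we get $|1-\Lambda(\lambda)|\geq c(|\lambda(\ell)|+|\lambda|^2)$ for $|\lambda|\leq\theta$. Integrating first in the direction of $\ell$, we bound the integral of item 3 by
\[C\int_{\lambda'\in\mathbb{R}^{r-1},\,|\lambda'|\leq\theta}\frac{d\lambda'}{|\lambda'|^2},\]
which is finite when $r-1\geq3$.
\end{proof}

\section{Markov chains and Brownian motion.}\label{secBM}

\subsection{Convergence to the boundary.}

\begin{lem}\label{convergence}
For $\eps$ small enough, the Markov chain $(x_n)$ with kernel $Q$ converges almost surely to a point of $U\subset\F$. In particular, $\nu_x$ is the weak limit of $\int m_y\,Q^n(x,dy)$.
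\end{lem}

\begin{proof}
Write $x_n=u_ne^{v_n}o$. Differentiating \eqref{eigen} at $\lambda=0$, we see that the conditional mean of $\alpha(v_{n+1}-v_n)$ is $2\langle\alpha,\rho\rangle+O(\eps)$. This is bounded below by a positive constant for every simple root $\alpha$. The jumps have uniformly bounded exponential moments. So, almost surely, $\liminf\alpha(v_n)/n>0$ by the law of large numbers for martingales, and $d(x_n,x_{n+1})=o(n)$ by the Borel--Cantelli lemma.

Now $u_n^{-1}u_{n+1}=e^{v_n}u_n'e^{-v_n}$, with $|u_n'|\leq Ce^{Cd(x_n,x_{n+1})}$. These increments therefore tend to the identity exponentially fast, and $u_n$ has a limit $u_\infty$. Finally, $m_{x_n}=(u_ne^{v_n})_*m_o$ tends to the Dirac mass at $u_\infty P$.
\end{proof}

\subsection{Dependence of the heat kernel on the metric.}

For a metric $g$ on $M$, let $Q_g$ be the kernel of $e^{\Delta_g}$ on $X$.

\begin{lem}\label{heat}
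If $g_k\to g_0$ uniformly on $M$, then $\eps(Q_{g_k})\to0$.
\end{lem}

\begin{proof}
Let $h_k(x,y)$ be the density of $Q_{g_k}$ with respect to the volume of $g_k$. The metrics $g_k$ are uniformly equivalent to $g_0$. By the Gaussian bound and the H\"older estimate for uniformly elliptic operators \cite{SC}, the $h_k$ are equicontinuous and satisfy $h_k(x,y)\leq Ce^{-cd(x,y)^2}$.

The Dirichlet forms and the $L^2$ scalar products of the $g_k$ converge in norm to those of $g_0$, on $H^1(X)$ and on $L^2(X)$ respectively. So the resolvents converge strongly, and the semigroups do too, by the Trotter--Kato theorem. Hence $h_k\to h_0$ locally uniformly. By $\Gamma$-invariance, the supremum defining $\eps(Q_{g_k})$ can be taken over a compact set. The Gaussian bound then gives the result.
\end{proof}

\section{Proof of theorem \ref{thmChain}.}\label{secMain}

In this section $\eps$ is small, and $\lambda$ is real with $|\lambda|\leq\theta$.

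\paragraph{The Green measure.}
For $n\geq1$, let $\Gr_n=\sum_{k<n}Q^k(o,\cdot)$ and
\[Z_n(v,u)=e^{2\rho(v)}\,\Gr_n\big(B(ue^vo,1)\big).\]
Let $E_n$ be the norm of $Z_n$ in $L^2(\fa\times U)$. By Minkowski's inequality, $E_n\leq C\int e^{\rho(\sigma(x))}\,d\Gr_n(x)$, so $E_n$ is finite. We will show that it is bounded independently of $n$. By Fubini's theorem, there is a constant $c_X$ such that, for every measure $\Gr$ on $X$ and every integrable function $V$,
\begin{equation}\label{fubini}
\int V\,d\Gr=c_X\iint e^{2\rho(v)}\left(\int_{B(u_0e^vo,1)}V\,d\Gr\right)du_0\,dv.
\end{equation}

We use two weights on $\fa$. The first one is $\varpi(h)=(1+|h|)^{-r-1}$. The second one is a Schwartz function
\[w(h)=\int\widehat w(\lambda)\,e^{i\lambda(h)}\,d\lambda\]
which is non-negative, has integral $1$, is positive on the closed unit ball, and has $\widehat w$ supported in $\{|\lambda|\leq\theta\}$. To obtain one, normalize the squared modulus of the Fourier transform of a bump function with small support.

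\paragraph{Approximate eigenfunctions.}
We define the following functions on $U$:
\[\phi_x^\lambda=F_\lambda(x,\eta_0)\,p_x^\lambda,\qquad\psi_x^\lambda=\int\phi_y^\lambda\,Q(x,dy)-\Lambda(\lambda)\,\phi_x^\lambda.\]
The defect $\psi^\lambda$ vanishes when $Q=Q_0$. In general, its contributions from different values of $\sigma$ are almost orthogonal. This leads to the main estimate:

\begin{pro}\label{orthogonal}
For all $n$ and all $|\lambda|\leq\theta$, we have $\left\|\int\psi_x^\lambda\,d\Gr_n(x)\right\|_2\leq C\eps\,(1+E_n)$.
\end{pro}

\paragraph{Proposition \ref{orthogonal} implies theorem \ref{thmChain}.}
Let $f_n^\lambda=\int\phi_x^\lambda\,Q^n(o,dx)$ and $J_n^\lambda=\int\phi_x^\lambda\,d\Gr_n(x)=\sum_{k<n}f_k^\lambda$. By the definition of $\psi^\lambda$,
\begin{equation}\label{telescope}
(1-\Lambda(\lambda))\,J_n^\lambda=f_0^\lambda-f_n^\lambda+\int\psi_x^\lambda\,d\Gr_n(x).
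\end{equation}
For $\lambda=0$ the left hand side vanishes and $f_0^0=p$. So
\begin{equation}\label{density}
\|f_n^0-p\|_2\leq C\eps\,(1+E_n).
\end{equation}
Since $|F_\lambda|\leq2$, we have $|f_n^\lambda|\leq2f_n^0$. Returning to \eqref{telescope}, we get
\[\|J_n^\lambda\|_2\leq C\,|1-\Lambda(\lambda)|^{-1}(1+\eps E_n).\]
Let $Y(v,u)=\int\widehat w(\lambda)\,e^{-i\lambda(v)}J_n^\lambda(u)\,d\lambda$. Plancherel's theorem and proposition \ref{gap}.3 give
\begin{equation}\label{upper}
\|Y\|_{L^2(\fa\times U)}\leq C(1+\eps E_n).
\end{equation}
This is the only point where we use $r\geq4$.

We now bound $Y$ from below. We have
\[Y(v,u)=\int p_x(u)\,w_x\big(\beta(x,u)-v\big)\,d\Gr_n(x),\qquad w_x(h)=\int\widehat w(\lambda)F_\lambda(x,\eta_0)\,e^{i\lambda(h)}\,d\lambda.\]
By the Cauchy estimates, the derivatives in $\lambda$ of $F_\lambda-1$ up to order $r+1$ are $O(\eps)$. Integrating by parts, we obtain $|w_x-w|\leq C\eps\varpi$. For $x\in B(ue^vo,1)$, we have $|\beta(x,u)-v|\leq1$, and hence $p_x(u)\geq ce^{2\rho(v)}$. Since $w\geq0$, it follows that
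\[|Y(v,u)|\geq c\,Z_n(v,u)-C\eps\int p_x(u)\,\varpi\big(\beta(x,u)-v\big)\,d\Gr_n(x).\]
By \eqref{harnack} and \eqref{fubini}, the last integral is at most
\[C\iint p_{x_0}(u)\,\varpi\big(\beta(x_0,u)-v\big)\,Z_n(v_0,u_0)\,du_0\,dv_0,\qquad x_0=u_0e^{v_0}o.\]
The kernel appearing here has integral $\int\varpi$ with respect to $(v,u)$. It has the same integral with respect to $(v_0,u_0)$: the substitution $u'=e^{-v_0}u_0^{-1}ue^{v_0}$ turns it into $p(u')\,\varpi(v_0-H(u')-v)\,du'\,dv_0$. By Schur's test, the expression above has norm at most $CE_n$ in $L^2(\fa\times U)$.

Comparing with \eqref{upper}, we find $E_n\leq C(1+\eps E_n)$. As $E_n$ is finite, this gives $E_n\leq C$ for all $n$ once $\eps$ is small. Then \eqref{density} becomes $\|f_n^0-p\|_2\leq C\eps$. By lemma \ref{convergence}, the measures $f_n^0\,du$ converge weakly to $\nu_o$, and $\nu_o$ is carried by $U$. So $\nu_o=f\,du$, with $\|f-p\|_2\leq C\eps$. Since $p$ is bounded below on $\{|u|<1\}$, this proves the estimate of the theorem on that open subset of $\F$.

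The constants do not depend on the choice of the pair $(o,\eta_0)$. Indeed, $G$ acts transitively on these pairs, and the spaces and operators of section \ref{secTransfer} do not involve this choice. We may therefore take any $x$ for $o$, and cover $\F$ by finitely many translates of $\{|u|<1\}$ under its stabilizer. This proves the theorem.\qed

\paragraph{Two lemmas.}
It remains to prove proposition \ref{orthogonal}. We fix $n$ and $\lambda$, and we write $\psi_x$, $F$, $\Lambda$, $\Lambda_0$ for $\psi_x^\lambda$, $F_\lambda$, $\Lambda(\lambda)$, $\Lambda_0(\lambda)$. Let $z(v)=\|Z_n(v,\cdot)\|_2$, so that $E_n=\|z\|_{L^2(\fa)}$. The first lemma turns $L^1$ estimates into $L^2$ estimates.

\begin{lem}\label{schur}
Let $\Gr\leq\Gr_n$ be a positive measure, and let $A$ be the right convolution by a probability measure on $U$. Let $v\in\fa$ and $b,\gamma>0$. If the functions $V_x$ satisfy
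\[|V_x|\leq b\,Ap_x,\qquad\|V_x\|_1\leq b\,\gamma^2\,\varpi(\sigma(x)-v)^2,\]
then $\left\|\int V_x\,d\Gr(x)\right\|_2\leq Cb\,\gamma\,(\varpi*z)(v)$.
\end{lem}

\begin{proof}
By \eqref{fubini}, we can write $\int V_x\,d\Gr=\iint Z_n(v_0,u_0)\,\widetilde V_{v_0,u_0}\,du_0\,dv_0$, where
\[|\widetilde V_{v_0,u_0}|\leq Cb\,Ap_{u_0e^{v_0}o},\qquad\|\widetilde V_{v_0,u_0}\|_1\leq Cb\,\gamma^2\varpi(v_0-v)^2.\]
Fix $v_0$. By \eqref{harnack}, $\int|\widetilde V_{v_0,u_0}(u)|\,du_0\leq Cb$ for all $u$. So Schur's test bounds the $L^2$ norm of the integral over $u_0$ by $Cb\,\gamma\,\varpi(v_0-v)\,z(v_0)$. We conclude by integrating over $v_0$.
\end{proof}

\begin{lem}\label{defect}
For every simple root $\alpha$, and for all $x\in X$, $t\in\mathbb{R}$, $v\in\fa$ and $j\geq1$:
\begin{enumerate}
\item $|\psi_x|\leq C\eps\,p_x$, and $\|(1-A_{\alpha,t})\psi_x\|_1\leq C\eps\,\chi\big(t-\alpha(\sigma(x))\big)$.
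\item $\left\|\pi_\alpha\int w(\sigma(y)-v)\,\psi_y\,Q^j(x,dy)\right\|\leq C\eps\,e^{-cj}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eigen}, we have $\psi_x=\int p_y^\lambda\,Q'(x,dy)$, where
\[Q'(x,dy)=F(y,\eta_0)\,Q(x,dy)-Q_0(x,dy)-\big(\Lambda F(x,\eta_0)-\Lambda_0\big)\,\delta_x(dy).\]
Proposition \ref{gap}.2 shows that $\int e^{Rd(x,y)}|Q'|(x,dy)\leq C\eps$. So item 1 follows from \eqref{harnack} and lemma \ref{average}.1.

For $g\in G$, let $\Theta_{go,g\eta_0}=g_*(\pi_\alpha p_o^\lambda)$. This is well defined, because the stabilizer $K_0$ of $(o,\eta_0)$ preserves $p_o^\lambda\,du$. By lemma \ref{poisson}.3, the family $\Theta$ belongs to $\B_\alpha$ and $\|\Theta\|\leq C$. Taking $g\in UA$, we see that
\[\pi_\alpha p_x^\lambda=e^{i\lambda(\sigma(x))}\,\Theta_{x,\eta_0}.\]
Hence $S_\lambda\Theta=\Lambda_0\Theta$, by \eqref{eigen} and $G$-equivariance. The same formula gives
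\[\pi_\alpha\psi_x=e^{i\lambda(\sigma(x))}\,\Psi_{x,\eta_0},\qquad\text{where }\Psi=(T_\lambda-\Lambda)(F\Theta).\]
Since $(S_\lambda-\Lambda_0)\Theta=0$, inequality \eqref{close} and proposition \ref{gap}.2 yield $\|\Psi\|\leq C\eps$. The total mass of $\Theta$ is a constant and $T_\lambda F=\Lambda F$, so $\Psi\in\B_\alpha^0$. The measure in item 2 is equal to
\[\int\widehat w(\lambda')\,e^{-i\lambda'(v)}\,e^{i(\lambda+\lambda')(\sigma(x))}\,(T^j_{\lambda+\lambda'}\Psi)_{x,\eta_0}\,d\lambda',\]
and proposition \ref{gap}.1 gives the bound.
\end{proof}

\paragraph{Proof of proposition \ref{orthogonal}.}
We decompose
\[\int\psi_x\,d\Gr_n(x)=\int_\fa D_v\,dv,\qquad D_v=\int w(\sigma(x)-v)\,\psi_x\,d\Gr_n(x).\]
Lemmas \ref{schur} and \ref{defect} give $\|D_v\|_2\leq C\eps\,(\varpi*z)(v)$. By Young's inequality,
\begin{equation}\label{diagonal}
\int\|D_v\|_2^2\,dv\leq C\eps^2E_n^2.
\end{equation}
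The next lemma says that, along each $U_\alpha$, the function $D_v$ oscillates only at scales close to $e^{-\alpha(v)}$.

\begin{lem}\label{scales}
For every simple root $\alpha$ and every $s\geq1$,
\[\int\Big(\|(1-A_{\alpha,\alpha(v)+s})D_v\|_2^2+\|A_{\alpha,\alpha(v)-s}D_v\|_2^2\Big)\,dv\leq C\eps^2\,s^{-2r-2}(1+E_n)^2.\]
\end{lem}

Let us first conclude. Set $I(h)=\int|\langle D_v,D_{v+h}\rangle|\,dv$. This is an even function of $h\in\fa$, and $I(h)\leq C\eps^2E_n^2$ by \eqref{diagonal}. If $|h|$ is large then, after possibly changing $h$ into $-h$, there is a simple root $\alpha$ such that $\alpha(h)=2s$ with $s\geq\max(1,c|h|)$. The operator
\[A=A_{\alpha,\alpha(v)+s}=A_{\alpha,\alpha(v+h)-s}\]
is self-adjoint, so
\[\langle D_v,D_{v+h}\rangle=\langle(1-A)D_v,D_{v+h}\rangle+\langle D_v,AD_{v+h}\rangle.\]
By \eqref{diagonal} and lemma \ref{scales}, we obtain $I(h)\leq C\eps^2\varpi(h)(1+E_n)^2$ for all $h$. Since $\|\int D_v\,dv\|_2^2\leq\int I(h)\,dh$ and $\varpi$ is integrable, the proposition follows.\qed

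\paragraph{Proof of lemma \ref{scales}.}
Separating the cases $|h|\leq\sqrt s$ and $|h|\geq\sqrt s$, we see that, for every $k$,
\begin{equation}\label{window}
w(h)\,\chi\big(s\pm\alpha(h)\big)\leq C_k\,s^{-k}\,\varpi(h)^2.
\end{equation}

For the first term, let $A=A_{\alpha,\alpha(v)+s}$ and $V_x=w(\sigma(x)-v)\,(1-A)\psi_x$. By lemma \ref{defect}.1 and \eqref{window},
\[|V_x|\leq C\eps\,\tfrac{1+A}{2}\,p_x,\qquad\|V_x\|_1\leq C\eps\,s^{-2r-2}\,\varpi(\sigma(x)-v)^2.\]
Lemma \ref{schur} gives $\|(1-A)D_v\|_2\leq C\eps\,s^{-r-1}(\varpi*z)(v)$, which is enough.

For the second term, let $A=A_{\alpha,\alpha(v)-s}$. Here the individual functions $A\psi_x$ need not be small, and the cancellation comes from the last steps of the chain. Let $j=\lceil L\log(2s)\rceil$, where $L$ is a constant to be chosen below. We write
\[\Gr_n=\Gr_{\min(j,n)}+\Gr_{n-j}Q^j,\]
the last term being absent when $n\leq j$. Let $D_v=D_v'+D_v''$ be the corresponding decomposition.

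By lemma \ref{defect}.1, lemma \ref{average}.2 and \eqref{window},
\[\|AD_v'\|_2\leq C_k\,\eps\,s^{-k}\int e^{\rho(\sigma(x))}\,\varpi(\sigma(x)-v)^2\,d\Gr_j(x).\]
The norm of the right hand side in $L^2(dv)$ is at most $C_k\,\eps\,s^{-k}C^j$. Whatever the value of $L$, this is at most $C\eps\,s^{-r-1}$ once $k$ is large enough.

Next, $AD_v''=\int AV_x\,d\Gr_{n-j}(x)$, where now
\[V_x=\int w(\sigma(y)-v)\,\psi_y\,Q^j(x,dy).\]
By \eqref{harnack} and \eqref{eigen}, we have $\int p_y\,Q(x,dy)\leq(1+\eps)\,p_x$. Therefore
\[|V_x|\leq b\,p_x,\qquad\text{with }b=C\eps\,(1+\eps)^j.\]
Put $h=\sigma(x)-v$. We have two bounds for $\|AV_x\|_1$. Lemmas \ref{average}.3 and \ref{defect}.2 give
\begin{equation}\label{near}
\|AV_x\|_1\leq Cb\,\big(e^{-cj}+\chi(s+\alpha(h))\big).
\end{equation}
The rapid decay of $w$ and the moment bound $\int(1+d(x,y))^k\,Q^j(x,dy)\leq C_k\,j^k$ give
\begin{equation}\label{far}
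\|AV_x\|_1\leq C\eps\int w(\sigma(y)-v)\,Q^j(x,dy)\leq C_k\,b\,j^k\,(1+|h|)^{-k}.
\end{equation}
We now fix $L$ so that $cL\geq3r+5$, where $c$ is the constant in \eqref{near}. If $|h|\leq\sqrt s$, we use \eqref{near} together with $\varpi(h)^2\geq cs^{-r-1}$. If $|h|\geq\sqrt s$, we use \eqref{far} with $k=6r+12$. In both cases,
\[\|AV_x\|_1\leq Cb\,s^{-2r-4}\,\varpi(h)^2.\]
Lemma \ref{schur} then gives $\|AD_v''\|_2\leq Cb\,s^{-r-2}(\varpi*z)(v)$. Finally, if $\eps\leq1/L$, then $b\leq C\eps s$. So the norm of $\|AD_v''\|_2$ in $L^2(dv)$ is at most $C\eps\,s^{-r-1}E_n$. This proves the lemma, and completes the proof of theorem \ref{thmChain}.\qed

\section{Proof of theorem \ref{thmBM}.}\label{secProofBM}

By lemma \ref{heat}, we can choose $\tau$ so that $\eps(Q_g)\leq\eps_0$. At integer times, the Brownian motion $\omega$ is the Markov chain with kernel $Q_g$. Since $(X,g)$ has bounded geometry, the distances $\sup_{n\leq t\leq n+1}d(\omega(n),\omega(t))$ have uniformly bounded exponential moments, so they are almost surely $o(n)$. The proof of lemma \ref{convergence} therefore shows that $\omega(t)$ converges, with the same limit as the chain. By theorem \ref{thmChain}, the measure $\nu_x$ has a density in $L^2$.

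We have $\nu_x=\int\nu_y\,Q_g(x,dy)$, and the heat kernel is positive. So the measures $\nu_x$ all have the same null sets. As $\gamma_*\nu_x=\nu_{\gamma x}$ for $\gamma\in\Gamma$, the set where the density of $\nu_x$ is positive is $\Gamma$-invariant up to a null set. By Moore's theorem, $\Gamma$ acts ergodically on $\F$. Hence this set has full measure, and $\nu_x$ is equivalent to the Lebesgue measure.\qed

\paragraph{Proof of corollary \ref{corPoisson}.}
There is a probability measure $\mu$ on $\Gamma$, with full support and finite first moment, such that restriction to $\Gamma o$ is an isometry from the bounded harmonic functions of $(X,g)$ onto the bounded $\mu$-harmonic functions \cite{LS,K1,BL}. Applying this to the functions $x\mapsto\int\varphi\,d\nu_x$, we see that $\nu_o$ is $\mu$-stationary. On the other hand, $\F$ carries a unique $\mu$-stationary measure \cite{BQ1}, and with this measure it is the Poisson boundary of $(\Gamma,\mu)$ \cite{K2}. So the map of the corollary is an isometry from $L^\infty(\F,\nu_o)$ onto the bounded harmonic functions. By theorem \ref{thmBM}, $L^\infty(\F,\nu_o)=L^\infty(\F,\mathrm{Leb})$.\qed

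\section{Proof of theorem \ref{thmPartial}.}

The manifold $\F'$ is a quotient of some $\F_\alpha$, so it is enough to treat $\F_\alpha$. Take $Q=Q_g$, with $\eps$ small by lemma \ref{heat}. The family $m=(m_x)$ belongs to $\B_\alpha$ and satisfies $Sm=m$. Hence $T_0m-m$ belongs to $\B^0_\alpha$ and has norm at most $C\eps$. By proposition \ref{gap}.1, the sequence
\[T_0^nm=m+\sum_{k<n}T_0^k(T_0m-m)\]
converges in $\B_\alpha$. By lemma \ref{convergence}, its limit is the family of the images of the $\nu_x$ in $\F_\alpha$. These images therefore have densities in $L^2$. The ergodicity argument of section \ref{secProofBM} shows that they are equivalent to the Lebesgue measure.\qed

\end{document}
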